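\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Free transport for convex potentials on subfactor planar algebras of any depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mc{P}$ be a subfactor planar algebra of finite or infinite depth. We show that every free Gibbs law on $\mc{P}$ with a convex potential generates the Guionnet--Jones--Shlyakhtenko tower, both as $C^*$-algebras and as von Neumann algebras. The potential need not be close to the quadratic one, nor uniformly convex. It suffices that its Hessian, evaluated at the law itself, lies above an explicit negative constant. For uniformly convex potentials we also prove that the law exists and is unique. Some hypothesis on the potential is necessary: we construct a free Gibbs law with a quartic potential whose von Neumann algebra contains a $\mathrm{II}_1$ factor with property (T).
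\end{abstract}

\maketitle

\section{Introduction}

By the work of Jones \cite{J99} and Popa \cite{P95}, subfactor planar algebras are exactly the standard invariants of extremal finite index subfactors. Guionnet, Jones, and Shlyakhtenko \cite{GJS10} realized a given $\mc{P}$ by completing the graded algebras $Gr_k^+\mc{P}$, with respect to the Temperley--Lieb trace, to a tower of $\mathrm{II}_1$ factors $M_{k,+}$. This trace solves the Schwinger--Dyson equation for a quadratic potential $v_0$. Other potentials give other traces \cite{GJSZJ12}, and one would like to know which of them produce the same tower.

Nelson \cite{N14}, building on the free monotone transport of Guionnet and Shlyakhtenko \cite{GS14}, proved that the tower is unchanged when $\mc{P}$ has finite depth and the potential is close to $v_0$. How close depends on the size of the principal graph. The 2-cabled version in \cite{CDS14} and the weighted graph version in \cite{HN17} are also perturbative and also need a finite graph.

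More is known for $n$-tuples of operators. Dabrowski, Guionnet, and Shlyakhtenko \cite{DGS17} obtain transport under uniform convexity in a Haagerup tensor norm, together with a technical assumption. Jekel \cite{Je19} obtains an isomorphism of von Neumann algebras when the Hessian is globally bounded above and below by positive constants, which excludes polynomials of degree greater than two. The $C^*$-isomorphism of \cite{JLS21} needs a Hessian near the identity. Recently Diez \cite{Di26} assumed only that the Hessian at the tuple is bounded and strictly positive, and proved that the von Neumann algebra \emph{embeds} in $L(\mathbb{F}_2)$. These papers allow non-analytic data, whereas our potentials are power series as in \cite{N14}. We do not use the recent isomorphisms between free group factors or semicircular algebras of different ranks \cite{O26,S26}.

In this paper we remove both the finite depth and the smallness hypotheses from \cite{N14}. A bounded positive solution of the Schwinger--Dyson equation is the law of an operator-valued random variable $X$. Theorem \ref{main} says that if the Hessian of the potential at $X$ is bounded below by a constant greater than $-1/(16\|X\|^2)$, then $X$ generates the tower of \cite{GJS10}, even at the $C^*$-level. This covers all convex potentials. For $n$-tuples it shows that every free Gibbs law with a convex polynomial potential generates the semicircular $C^*$-algebra. Theorem \ref{existence} gives existence and uniqueness of the solution under uniform convexity, and Corollary \ref{small} recovers the isomorphism of \cite{N14} in any depth, with explicit constants depending only on the index. Theorem \ref{counter} shows that the statement for arbitrary potentials is false, already for von Neumann algebras in finite depth. We do not claim that $1/16$ is optimal, or that our transport is monotone.

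The isomorphism is a limit of products of conditional expectations. We take a semicircular variable $S$ free from $X$, and for each angle $\theta$ consider the algebra $N_\theta$ of elements killed by $-\sin\theta\,\partial_X+\cos\theta\,\partial_S$. Then $N_0$ is generated by $X$ and $N_{\pi/2}$ by $S$. We show that Kato's parallel transport \cite{K50} along the subspaces $L^2(N_\theta)$ exists. Being unitary and completely positive, it is multiplicative. This is a form of transport along the heat flow (\emph{cf.} \cite{KM12} and \cite{Je19}) in which no differential equation for the transport map has to be solved. The estimates come from Dabrowski's commutation formula \cite{D14} and a free version of the Helffer--Sj\"ostrand representation \cite{HS94}.

\section{Planar Algebras}

We use the notation $Gr_k\mc{P}$, $Gr_0[[\mc{P}]]$, and $TL_\infty$ of \cite{N14}. Inner products are linear in the second variable. Fix a subfactor planar algebra $\mc{P}$ with loop parameter $\delta>1$.

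\subsection{Subfactor planar algebras}

Instead of embedding $\mc{P}$ in a graph planar algebra, we realize it by a bimodule. By \cite{P95} and \cite{J99} (see also \cite{B03}), after an amplification there are finite factors $B_\pm$ and an extremal $B_+$-$B_-$ bimodule $H_+$, with both dimensions equal to $\delta$, whose planar algebra is $\mc{P}$. Let $B=B_+\oplus B_-$ with the trace $\tau(1_\pm)=1$, and let $H=H_+\oplus\overline{H_+}$ with its conjugation $h\mapsto\bar h$. Tensor products of bimodules are over $B$, and $H^n=H^{\otimes n}$. The letters $h,k$ denote bounded vectors. Fix a finite basis $\{e_i\}$, so that $h=\sum_i e_i\ip{e_i,h}_B$, and put $\cup=\sum_i e_i\otimes\bar e_i$. We use the following standard facts.
\begin{enumerate}
\item[(P1)] $\mc{P}_n$ is the space of $B$-central vectors in $H^{2n}$. Tangles act through $\cup\colon L^2(B)\to H^2$ and its adjoint $h\otimes k\mapsto\ip{\bar h,k}_B$. In particular $\sum_i\ip{\bar e_i,\bar e_i}_B=\delta$.
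\item[(P2)] The rotation $\rho$ of central vectors, given by $\ip{\rho x,h\otimes y}=\ip{x,y\otimes h}$, is unitary. Bending strings preserves the norm $\|T\|_2=(\operatorname{Tr}T^*T)^{1/2}$ of a bimodule map $T\colon H^m\to H^n$.
\item[(P3)] Non-zero sub-bimodules of $H^n$ have dimension at least $1$. Thus $\|T\|\leq\|T\|_2$ for bimodule maps defined on a finite direct sum of the $H^n$.
\end{enumerate}
The arguments through Section \ref{transport} apply equally to $B=\C$, $H=\C^n$, $\delta=n$, which we call the \emph{scalar case}.

\subsection{Fields and formal power series}

All von Neumann algebras $M\supset B$ carry a faithful normal finite trace extending $\tau$.

\begin{defi}
An \emph{$L^2$-field} in $M$ is a bounded bimodule map $X\colon H\to L^2(M)$ with $X(\bar h)=X(h)^*$. These form a real Hilbert space under $\ip{X,Y}=\sum_i\tau(X(e_i)^*Y(e_i))$, with norm $\|\cdot\|_2$. We call $X$ a \emph{field} if every $X(e_i)$ lies in $M$, and then set
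\[
\|X\|=\Big\|\sum_iX(e_i)X(e_i)^*\Big\|^{1/2},\qquad A_X=C^*(B,X(e_i)),\qquad M_X=W^*(B,X(e_i)).
\]
\end{defi}

Multiplication by $X$ defines maps $m_l\colon H\otimes L^2(M)\to L^2(M)$ and $m_r\colon L^2(M)\otimes H\to L^2(M)$, both of norm $\|X\|$. The algebra $\T$ of \emph{polynomials} is the tensor $*$-algebra of bounded vectors in the $H^n$, $n\geq0$. Let $\T^{(r)}$ be its completion for $\|P\|_r=\sum_nr^n\|\ip{P_n,P_n}_B\|^{1/2}$. Evaluation $P\mapsto P(X)$ is a contraction $\T^{(r)}\to A_X$ when $\|X\|\leq r$.

A \emph{power series map} of radius $R$ is a sequence $\xi$ of bimodule maps $\xi_n\colon H\to H^n$ that commute with conjugation and satisfy $\sum R^n\|\xi_n\|<\infty$. It defines a map $X\mapsto\xi(X)$ on fields. All its derivatives are bounded on balls of radius $r<R$, uniformly in $M$. By (P3),
\begin{equation}\label{derivative}
\|\xi'(X)\eta\|_2\leq\sum_n n\|\xi_n\|_2\|X\|^{n-1}\|\eta\|_2 .
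\end{equation}

A \emph{potential} of radius $R$ is a series $v=\sum v_n$ of central vectors $v_n\in H^n$ with $\bar v_n=v_n=\rho v_n$ and
\[
|v|_R:=\sum_nR^n\|v_n\|_2<\infty .
\]
Outside the scalar case only even $n$ occur. The cyclic gradient $\D v$ is the power series map with components $h\mapsto n(\cup^*\otimes1)(h\otimes v_n)$, which have $\|\cdot\|_2$-norm $n\|v_n\|_2$. By (P2), $\D v(X)$ is the gradient of $X\mapsto\tau(v(X))$. The quadratic potential is $v_0=\frac12\cup$, and $\D v_0(X)=X$.

\subsection{The Guionnet--Jones--Shlyakhtenko construction}

We call $f\in Gr_0[[\mc{P}]]$ a \emph{law} if $f_0=1$, $\rho f=f$, $\ip{f,P^*P}\geq0$ for all $P\in\T$, and $\ip{f,\cup^n}$ grows at most exponentially. Positivity means that the matrices of boxes $[f_{m+n}\colon H^m\to H^n]$ are positive, so this notion depends only on $\mc{P}$. By the GNS construction and the inequality $e_i\bar e_i\leq\cup$, laws are exactly the functionals $P\mapsto\tau(P(X))$ given by fields $X$. Capping the top strings with $f$ and closing the side strings gives normalized traces $Tr_k^f$ on $Gr_k^\pm\mc{P}$.

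Let $K$ be a finite direct sum of the $H^n$, and let $B\subset A\subset M$ be a $C^*$-algebra. Write $\G_K(A)$ for the algebra of endomorphisms of the right Hilbert module $K\otimes A$ that commute with the left action of $B$. A basis of $K$ identifies $\G_K(A)$ with the commutant of $B$ in a corner $pM_m(A)p$, where $p\in M_m(B)$. We abbreviate $\G_k=\G_{H^k}$. The maps $x\mapsto1_H\otimes x$ make the $\G_k(A)$ a tower, with traces $\delta^{-k}\operatorname{Tr}\otimes\tau$.

By (P1), applying $X$ to the top strings gives $*$-homomorphisms
\begin{equation}\label{evaluation}
(Gr_k\mc{P},Tr_k^f)\longrightarrow\G_k(A_X)
\end{equation}
that respect traces, shadings, and inclusions. The image consists of the elements with polynomial entries. Such elements are norm dense in $\G_K(A_X)$ and $L^2$-dense in $\G_K(M_X)$, for any $K$. Indeed, the conditional expectation of $pM_m(M_X)p$ onto the commutant of $B$ is the projection onto central vectors. It commutes with evaluation, which is bimodular, and so it preserves polynomial matrices.

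For $D\supset B$ let $\K_D=L^2(D)\otimes H\otimes L^2(D)$. We write its elementary tensors as $a\,dh\,b$, and set $(a\,dh\,b)^\dagger=b^*\,d\bar h\,a^*$ and $(a\,dh\,b)\#Y=aY(h)b$. The \emph{semicircular field} free from $D$ over $B$ is $S(h)=\ell(h)+\ell(\bar h)^*$, acting on the Fock space (\emph{cf.} \cite{S99})
\begin{equation}\label{fock}
L^2(D*_BM_S)=\bigoplus_{m\geq0}L^2(D)\otimes(H\otimes L^2(D))^{\otimes m}.
\end{equation}
Its law is $TL_\infty$. Hence $\G_k(M_S)=M_{k,+}\oplus M_{k,-}$ is the tower of \cite{GJS10}.

Let $S_1,\dots,S_m$ be free semicircular fields, free from $D$. Let $J=(J_j)\colon\K_D\to\K_D^{\oplus m}$ be bounded and $D$-bimodular, and suppose it commutes with $\dagger$. Then the field $Y(h)=\sum_j(J_j\,dh)\#S_j$ satisfies
\begin{equation}\label{khintchine}
\|Y\|\leq(1+\sqrt\delta)\|J\|,
\end{equation}
since its row of creation operators has norm at most $\|J\|$, and its row of annihilation operators has norm at most $\sqrt\delta\|J\|$ by (P1).

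\section{Free Gibbs Laws}

\subsection{The differential operators}

Let $X$ be a field and $M=M_X$. The free difference quotient $\partial$ is the derivation on $\T$ with $\partial B=0$ and $\partial h=dh$. We evaluate it at $X$, so that it takes values in $\K=\K_M$. A \emph{polynomial form} is a finite sum of terms $a\,dh\,b$ with $a,b$ polynomials in $X$.

The Jacobian $\J\xi(X)$ of a power series map is the $M$-bimodular operator on $\K$ sending $dh$ to $\partial(\xi(h))$. It is the sum of the operators $(m_r^a\otimes1\otimes m_l^b)(1\otimes\xi_{a+b+1}\otimes1)$, so it is bounded for $\|X\|<R$. The \emph{Hessian} of a potential is $\Hs=\J\D v(X)$. Each of its summands is a box $v_n$ with one string down, one string up, and the others attached to $X$. Since $m_l^*=(1\otimes m_l)(\cup\otimes1)$, and likewise for $m_r$, taking adjoints reflects this diagram. As $\bar v_n=v_n=\rho v_n$, the Hessian is self-adjoint.

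\begin{defi}
An $L^2$-field $\zeta$ in $M_X$ is the \emph{conjugate field} of $X$ (\emph{cf.} \cite{V98}, \cite{S00}) if
\begin{equation}\label{SD}
\ip{\zeta(h),P(X)}=\ip{dh,\partial P}\qquad\text{for all }h\text{ and all }P\in\T .
\end{equation}
We say that $X$, or its law, is \emph{free Gibbs with potential $v$} if $v$ has radius $R>\|X\|$ and $\zeta=\D v(X)$.
\end{defi}

In each degree, both sides of (\ref{SD}) pair $\bar h\otimes P$ with a central vector. It therefore suffices to test the equation on central vectors, where it is the Schwinger--Dyson planar tangle of \cite{N14}.

Define $(a\,dh\,b\mid a'\,dk\,b')=a\ip{\bar h,E_B(ba')k}_Bb'$, so that $\ip{u,u'}=\tau((u^\dagger\mid u'))$. Applying (\ref{SD}) to $bPa$ and using the Leibniz rule gives
\begin{equation}\label{adjoint}
\partial^*(a\,dh\,b)=a\zeta(h)b-a(dh\mid\partial b)-(\partial a\mid dh)b .
\end{equation}
So when $\zeta$ exists, $\partial$ is well defined on $\T(X)$ and closable, and we keep the symbol $\partial$ for its closure. Evaluation is then injective on $\T$. Indeed, if $P(X)=0$ then the lower degree polynomials $(dh\mid\partial P)$ vanish at $X$, and their leading terms determine that of $P$.

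For the rest of this subsection and the next, $X$ is free Gibbs and $\xi=\D v$. Define maps from polynomial forms to $\K\otimes_M\K$ by $\partial_l(a\,dh\,b)=(\partial a)\,dh\,b$ and $\partial_r(a\,dh\,b)=a\,dh\,(\partial b)$. Coassociativity of $\partial$ says that $\partial_l\partial=\partial_r\partial$. The first assertion below is Dabrowski's formula \cite{D14}, and the second is Voiculescu's free Poincar\'e inequality (\emph{cf.} \cite{D10}), both in our setting.

\begin{lem}\label{forms}
Let $u$ be a polynomial form, $y\in\dom\partial$, and $\gamma=1/(8\|X\|^2)$. Then
\begin{gather}
\partial\partial^*u=\Hs u+\partial_l^*\partial_ru+\partial_r^*\partial_lu,\label{commute}\\
\|y-E_By\|_2\leq2\|X\|\,\|\partial y\|,\label{poincare}\\
\|\partial_lu\|^2+\|\partial_ru\|^2+\ip{u,\Hs u}\geq\gamma\|u\|^2.\label{hodge}
\end{gather}
\end{lem}

\begin{proof}
Let $u=a\,dh\,b$ and write $\partial a=a_1\,dk\,a_2$ and $\partial b=b_1\,dk'\,b_2$, omitting sums. By (\ref{adjoint}),
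\begin{align*}
\partial_l^*\partial_ru&=a\zeta(h)\partial b-a(dh\mid\partial b_1)\,dk'\,b_2-(\partial a\mid dh)\partial b,\\
\partial_r^*\partial_lu&=(\partial a)\zeta(h)b-(\partial a)(dh\mid\partial b)-a_1\,dk\,(\partial a_2\mid dh)b .
\end{align*}
Coassociativity gives $\partial(dh\mid\partial b)=(dh\mid\partial b_1)\,dk'\,b_2$ and $\partial(\partial a\mid dh)=a_1\,dk\,(\partial a_2\mid dh)$. Hence differentiating (\ref{adjoint}) yields these six terms together with $a\,\partial(\zeta(h))\,b=\Hs u$. This is (\ref{commute}).

Define $\sigma\colon\K\to L^2(M)$ by
\[
\sigma(a\,dh\,b)=aX(h)E_B(b)-aE_B(X(h)b).
\]
Then $\|\sigma\|\leq2\|X\|$, and a telescoping sum gives $\sigma\partial y=y-E_By$. This proves (\ref{poincare}).

Let $\sigma_2=1\otimes1\otimes\sigma$ on $L^2(M)\otimes H\otimes\K=\K\otimes_M\K$. For $u=a\,dh\,b$ we have
\[
\partial\sigma u=\sigma_2\partial_lu+a\,dh\,E_B(b),\qquad \sigma_2\partial_ru=u-a\,dh\,E_B(b).
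\]
Thus $u=\partial\sigma u-\sigma_2(\partial_l-\partial_r)u$ for every polynomial form. Pairing with $u$ gives
\[
\|u\|\leq2\|X\|\big(\|\partial^*u\|+\|(\partial_l-\partial_r)u\|\big).
\]
By (\ref{commute}), the left side of (\ref{hodge}) equals $\|\partial^*u\|^2+\|(\partial_l-\partial_r)u\|^2$, and (\ref{hodge}) follows.
\end{proof}

\subsection{The heat semigroups}

Let $Q\geq0$ be a bimodule endomorphism of $H$ commuting with conjugation, acting on the middle factor of $\K$. Let $\Delta_Q$ be the self-adjoint operator associated with the closure of the form $\|Q^{1/2}\partial y\|^2$ on polynomials. We use two facts about closable real derivations \cite{S90,DL92}. The semigroup $e^{-t\Delta_Q}$ consists of trace-preserving unital completely positive maps. The bounded elements in the domain of the closure form a $*$-algebra on which the Leibniz rule holds.

Let $-\Delta_Q^\otimes$ be the generator of $e^{-t\Delta_Q}\otimes1\otimes e^{-t\Delta_Q}$ on $\K$. Polynomial forms are a form core for it. Indeed, they are dense in $W\otimes H\otimes W$, where $W$ is the form domain of $\Delta_Q$ with its graph norm, and this is a form core by the spectral theorem. We omit the subscript when $Q=1$. Thus (\ref{hodge}) says that $\Delta^\otimes+\Hs\geq\gamma$.

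\begin{lem}\label{semigroup}
The maps $e^{-t\Delta_Q}$ preserve $A_X$ and $\dom\partial$, and on $\dom\partial$ we have
\[
\partial e^{-t\Delta_Q}=e^{-t(\Delta_Q^\otimes+\Hs Q)}\partial .
\]
\end{lem}

\begin{proof}
Fix $\|X\|<r_0<R$. Applying (\ref{commute}) to $u=Q\partial P$ and using coassociativity gives
\begin{equation}\label{generator}
\partial\Delta_QP=(\Delta_Q^\otimes+\Hs Q)\partial P
\end{equation}
for polynomials $P$. By (\ref{adjoint}), $\Delta_Q(P(X))=(LP)(X)$ for a power series $LP$. If $P$ is homogeneous of degree $n$, then $LP$ has $n$ terms in which $\xi Q$ is substituted for one letter. For each $j\geq0$ it also has at most $2n$ terms in which two letters are contracted around the expectation of the $j$ letters between them. As $\sum_j(\|X\|/r_0)^j<\infty$, we get $\|LP\|_r\leq Cn\|P\|_r$ uniformly for $r\in[r_0,R]$.

For arbitrary $P$ it follows that $\|LP\|_{re^{-s}}\leq C(es)^{-1}\|P\|_r$ when $r_0\leq re^{-s}<r\leq R$. Put $t_0=C^{-1}\log(R/r_0)$. Passing from $R$ to $r_0$ in $m$ equal steps gives $\|L^mP\|_{r_0}\leq m!\,t_0^{-m}\|P\|_R$. Hence for a polynomial $P$ and $|t|<t_0$, the series $P(t)=\sum_m(-t)^mL^mP/m!$ converges in $\T^{(r_0)}$.

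All operators in (\ref{generator}) are closed, so the identity extends to $\T^{(r_0)}$. Thus $P(t)(X)$ and $\partial P(t)$ solve the Cauchy problems for $-\Delta_Q$ and $-(\Delta_Q^\otimes+\Hs Q)$. This proves the assertions for polynomials and $0\leq t<t_0$. Density and the semigroup law give the rest.
\end{proof}

\subsection{Adding a semicircular field}\label{adding}

Suppose $X$ has a conjugate field $\zeta$, and let $\M=M*_BM_S$. The difference quotient of the field $(X,S)$ over $H\oplus H$ is $\nabla=(\partial_X,\partial_S)$, and both components take values in $\K_\M$.

In (\ref{fock}), a polynomial in $X$ and $S$ is a sum of tensors $a_0\otimes h_1\otimes a_1\otimes\cdots\otimes h_m\otimes a_m$ with $a_j\in\T(X)$. Induction on $m$, using $S(h)=\ell(h)+\ell(\bar h)^*$, gives the following rule. The operator $\partial_S$ replaces one $h_j$ by $dh_j$, the operator $\partial_X$ replaces one $a_j$ by $\partial a_j$, and we sum over $j$. The tensors on either side of the differential are read as vectors in (\ref{fock}). In each sum, terms with different $(m,j)$ are orthogonal. We record three consequences.
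\begin{enumerate}
\item[(F1)] For polynomials $F$ in $X,S$ and $u\in\K_M$, we have $\ip{u\#S,F}=\ip{u,\partial_SF}$ and $\ip{\zeta(h),F}=\ip{dh,\partial_XF}$. The first identity does not require $\zeta$ to exist.
\item[(F2)] $\partial E_M=(E_M\otimes1\otimes E_M)\partial_X$, and similarly for $M_S$ and $\partial_S$. So on $L^2(M)$ and on $L^2(M_S)$, the closure of $\nabla$ restricts to the closed difference quotient of $X$ and of $S$, respectively.
\item[(F3)] The closure of $\partial_S$ has kernel $L^2(M)$. The closure of $\partial_X$ has kernel $L^2(M_S)$, by (\ref{poincare}) applied to each factor $L^2(M)$ of (\ref{fock}).
\end{enumerate}

\section{Free Transport}\label{transport}

Throughout this section $X$ is free Gibbs with potential $v$, and its Hessian satisfies
\begin{equation}\label{curvature}
\Hs\geq-\kappa\qquad\text{for some }0\leq\kappa<\frac{1}{16\|X\|^2}=\frac\gamma2 .
\end{equation}
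This is invariant under rescaling $X$, so we may assume $\|X\|+\|S\|<R$. By (F1), $(X,S)$ is then free Gibbs over $H\oplus H$, with Hessian $\operatorname{diag}(\Hs,1)$. Constants $C$ may depend on $X$ and $v$.

\subsection{Constructing the transport map}

For $\theta\in[0,\pi/2]$ let
\[
\partial_\theta=\cos\theta\,\partial_X+\sin\theta\,\partial_S,\qquad\partial_\theta^\perp=-\sin\theta\,\partial_X+\cos\theta\,\partial_S .
\]
Let $\Delta_\theta$ be the Laplacian of $\partial_\theta^\perp$. It is $\Delta_Q$ for the projection $Q$ onto the direction $(-\sin\theta,\cos\theta)$. The fixed points of its semigroup form a von Neumann algebra $N_\theta$ with $B\subset N_\theta\subset\M$, and $E_\theta=\lim_{t\to\infty}e^{-t\Delta_\theta}$ is the trace-preserving conditional expectation onto it. By (F3), $N_0=M_X$ and $N_{\pi/2}=M_S$. On $\K_\M$ define
\[
\Lambda_\theta=\Delta_\theta^\otimes+\sin^2\theta\,\Hs+\cos^2\theta .
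\]

\begin{lem}\label{gap}
There is $\lambda>0$ such that $\Lambda_\theta\geq\lambda$ for all $\theta\in[0,\pi/2]$.
\end{lem}

\begin{proof}
Separating the last or the first factor in (\ref{fock}) gives $L^2(\M)=\mc{F}_l\otimes L^2(M)=L^2(M)\otimes\mc{F}_r$. So $\K_\M=\mc{F}_l\otimes\K_M\otimes\mc{F}_r$, and $\Hs$ acts on the middle factor. Fix a polynomial form $u\in\K_\M$ of norm one and put
\[
p^2=\ip{u,\Delta_\theta^\otimes u},\qquad q^2=\ip{u,(1\otimes\Delta^\otimes\otimes1)u},\qquad\mu=\ip{u,\Hs u},
\]
with $p,q\geq0$, where $\Delta^\otimes$ belongs to $X$. Then $\mu\geq-\kappa$, and $q^2+\mu\geq\gamma$ by (\ref{hodge}).

By Subsection \ref{adding}, $(1\otimes1\otimes E_M)\partial_X=1_{\mc{F}_l}\otimes\partial$, whereas $(1\otimes1\otimes E_M)\partial_S$ retains only the term $j=m$ and is a contraction. Apply this to the left leg of $u$, and its mirror image to the right leg. The triangle inequality gives $q\sin\theta\leq p+\sqrt2\cos\theta$, so $q^2\sin^2\theta\leq3(p^2+\cos^2\theta)$. Therefore
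\[
\ip{u,\Lambda_\theta u}\geq\tfrac13\sin^2\theta\,(q^2+3\mu)\geq\tfrac13\sin^2\theta\,(\gamma-2\kappa).
\]
For $\theta$ near $0$ we use instead $\Lambda_\theta\geq\cos^2\theta-\kappa\sin^2\theta$.
\end{proof}

Let $\mc{W}_\theta=L^2(N_\theta)\cap\dom\nabla$. For $y\in\dom\nabla$ set
\[
\Lip(y)=\sup\{\|(\nabla y)a\|\colon a\in\M,\ \|a\|_2\leq1\}\in[0,\infty].
\]

\begin{lem}\label{step}
If $y\in\mc{W}_\phi$, then $E_\theta y\in\mc{W}_\theta$. Moreover, with $\epsilon=|\theta-\phi|$,
\[
\|y-E_\theta y\|_2\leq C\epsilon\|\nabla y\|,\qquad\|\nabla E_\theta y\|\leq(1+C\epsilon)\|\nabla y\|,\qquad\Lip(E_\theta y)\leq(1+C\epsilon)\Lip(y).
\]
\end{lem}

\begin{proof}
Let $y_t=e^{-t\Delta_\theta}y$ and $Z=\sin\theta\cos\theta\,(1-\Hs)$. The two components of Lemma \ref{semigroup} read
\[
\partial_\theta^\perp y_t=e^{-t\Lambda_\theta}\partial_\theta^\perp y,\qquad
\partial_\theta y_t=e^{-t\Delta_\theta^\otimes}\partial_\theta y-\int_0^te^{-(t-s)\Delta_\theta^\otimes}Ze^{-s\Lambda_\theta}\partial_\theta^\perp y\,ds .
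\]
By Lemma \ref{gap},
\[
\|y-E_\theta y\|_2^2=2\int_0^\infty\|\partial_\theta^\perp y_t\|^2\,dt\leq\lambda^{-1}\|\partial_\theta^\perp y\|^2 .
\]
Now let $t\to\infty$. Since $\nabla$ is closed, $E_\theta y\in\dom\nabla$ and
\begin{equation}\label{HS}
\partial_\theta^\perp E_\theta y=0,\qquad\partial_\theta E_\theta y=(E_\theta\otimes1\otimes E_\theta)\big(\partial_\theta y-Z\Lambda_\theta^{-1}\partial_\theta^\perp y\big).
\end{equation}
Because $\partial_\phi^\perp y=0$, we have $\partial_\theta y=\cos(\phi-\theta)\partial_\phi y$ and $\partial_\theta^\perp y=\sin(\phi-\theta)\partial_\phi y$. The first two estimates follow.

The maps $e^{-t\Delta_\theta}$ are $N_\theta$-bimodular, and hence so are $\Lambda_\theta^{-1}$ and $E_\theta\otimes1\otimes E_\theta$. So is $Z$. Thus $\|(\nabla E_\theta y)a\|\leq(1+C\epsilon)\|(\nabla y)a\|$ for $a\in N_\theta$. By (\ref{HS}), replacing an arbitrary $a\in\M$ by $E_\theta(aa^*)^{1/2}$ changes neither the left side nor $\|a\|_2$. This gives the third estimate.
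\end{proof}

\begin{prop}\label{vN}
There is a trace-preserving $*$-isomorphism $\alpha\colon M_X\to M_S$ which is the identity on $B$. Both $\alpha$ and $\alpha^{-1}$ preserve the domains of the difference quotients, and they increase $\|\partial y\|$ and $\Lip(y)$ by at most a constant factor.
\end{prop}

\begin{proof}
Divide $[0,\pi/2]$ into $N=2^n$ equal parts with endpoints $\theta_j$, and let
\[
V_n=E_{\theta_N}\cdots E_{\theta_1}E_{\theta_0}\colon L^2(M_X)\to L^2(M_S).
\]
By Lemma \ref{step}, any product of the $E_\theta$ along a monotone sequence of angles increases $\|\nabla y\|$ and $\Lip(y)$ by at most a fixed factor. For $y\in\mc{W}_0$, Pythagoras' theorem then gives
\begin{equation}\label{loss}
0\leq\|y\|_2^2-\|V_ny\|_2^2\leq N\cdot CN^{-2}\|\nabla y\|^2 .
\end{equation}

Insert the midpoints $\phi_j$ one at a time. For $z\in\mc{W}_{\pi/2}$ this writes $\ip{z,(V_n-V_{n+1})y}$ as a sum of $N$ terms
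\[
\ip{(1-E_{\phi_j})z_j,(1-E_{\phi_j})y_j},
\]
where $y_j\in\mc{W}_{\theta_j}$ and $z_j\in\mc{W}_{\theta_{j+1}}$ are images of $y$ and $z$ under monotone products. The sum is at most $CN^{-1}\|\nabla y\|\|\nabla z\|$ in modulus. Taking $z=(V_n-V_{n+1})y$, we obtain
\[
\|(V_n-V_{n+1})y\|_2^2\leq C2^{-n}\|\nabla y\|^2 .
\]
So $V_n$ converges strongly to an operator $\alpha$, which is an isometry by (\ref{loss}). The adjoint $V_n^*$ is the same product in reverse order, so $\alpha^*$ is an isometry too.

As limits of products of conditional expectations, $\alpha$ and $\alpha^*$ restrict to mutually inverse trace-preserving unital completely positive maps that fix $B$. The positive element $\alpha(y^*y)-\alpha(y)^*\alpha(y)$ has trace zero, so $\alpha$ is multiplicative. The bounds on $\|\nabla y\|$ and $\Lip(y)$ pass to the limit because $\nabla$ is closed, and (F2) finishes the proof.
\end{proof}

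\subsection{Equality of the $C^*$-algebras}

Put $\G=\G_K$ for $K=L^2(B)\oplus H$, with the trace $\operatorname{Tr}\otimes\tau$. The maps $\partial$, $\alpha$, and $P_t=e^{-t\Delta}$ are $B$-bimodular, and we apply them entrywise. The next lemma combines the Haagerup--Bo\.zejko inequality \cite{B99} with Nash's argument \cite{N58}. That comparable Dirichlet forms transfer ultracontractivity is also noted in \cite{Di26}.

\begin{lem}\label{ultra}
For $Y\in\{X,S\}$, $y\in\G(M_Y)$, and $0<t\leq1$ we have $\|P_ty\|\leq Ct^{-3/8}\|y\|_8$ and $P_ty\in\G(A_Y)$.
\end{lem}

\begin{proof}
First let $Y=S$, and decompose $y=\sum y_n$ by degree in the Fock space, so that $\|\partial y\|^2=\sum n\|y_n\|_2^2$. The element $y_n$ acts as $\sum_{a+b=n}y_{a,b}\otimes1$, where $y_{a,b}\colon K\otimes H^b\to K\otimes H^a$ is obtained from $y_n$ by bending strings. By (P2) and (P3), $\|y_n\|\leq(n+1)\|y_n\|_2$. So the projection onto degrees less than $m$ has norm at most $m^{3/2}$ from $L^2$ to $L^\infty$, and by duality from $L^1$ to $L^2$. It follows that
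\[
\|y\|_2^2\leq C\big(s^{-3}\|y\|_1^2+s\|\partial y\|^2\big),\qquad0<s\leq1 .
\]
By Proposition \ref{vN} this inequality also holds for $Y=X$.

In either case let $\|y\|_1=1$ and $g(t)=\|P_ty\|_2^2$. Then $\|P_ty\|_1\leq1$ and $g'=-2\|\partial P_ty\|^2$. While $g\geq2C$, the choice $s=(2C/g)^{1/3}$ gives $g'\leq-C'g^{4/3}$ with $C'>0$. Hence $g(t)\leq C''t^{-3}$ for $t\leq1$. By duality, $P_t\colon L^2\to L^\infty$ has norm $O(t^{-3/2})$, and interpolation with $L^\infty\to L^\infty$ gives the stated bound. Finally, $\G(A_Y)$ is $L^2$-dense in $\G(M_Y)$ and is preserved by $P_t$ (Lemma \ref{semigroup}). So $P_ty\in\G(A_Y)$.
\end{proof}

\begin{lem}\label{continuous}
Let $Y\in\{X,S\}$. If $Z$ is a field in $M_Y$ with $Z(h)\in\dom\partial$ and $\Lip(Z(h))<\infty$ for all $h$, then $Z(h)\in A_Y$ for all $h$.
\end{lem}

\begin{proof}
Let $z\in\G(M_Y)$ be the self-adjoint matrix whose off-diagonal blocks are the row $(Z(e_i))_i$ and its adjoint, and whose diagonal blocks vanish. Then $\|(\partial z)a\|\leq C\|a\|_2$ for $a\in\G(M_Y)$.

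Put $R_t=(1+t\Delta)^{-1}$ and $w=z-R_tz=t\Delta R_tz$. We have $\partial(w^7)=q\,\partial w$, where $q$ is the function $(a^7-b^7)/(a-b)$ of the left and right multiplications by $w$. This function lies between $0$ and $\frac72(a^6+b^6)$. Therefore
\[
\|w\|_8^8=t\ip{\partial z-\partial w,q\,\partial w}\leq\tfrac t4\ip{\partial z,q\,\partial z}\leq\tfrac{7t}4\|(\partial z)w^3\|^2\leq Ct\|w\|_8^6 ,
\]
and so $\|z-R_tz\|_8\leq C\sqrt t$. It follows that $\|(1-P_t)R_{2t}z\|_8\leq t\|\Delta R_{2t}z\|_8\leq C\sqrt t$.

By Lemma \ref{ultra}, $z_t=P_tR_tz$ lies in $\G(A_Y)$ and
\[
\|z_t-z_{2t}\|\leq Ct^{-3/8}\|R_tz-P_tR_{2t}z\|_8\leq Ct^{1/8}.
\]
So $z_{2^{-n}}$ converges in norm. Its $L^2$-limit is $z$, whence $z\in\G(A_Y)$.
\end{proof}

\subsection{Tower of non-commutative probability spaces}

\begin{thm}\label{main}
Let $\mc{P}$ be a subfactor planar algebra of any depth. Let $f$ be a free Gibbs law whose field $X$ satisfies (\ref{curvature}). Then there is a trace-preserving $*$-isomorphism $\alpha\colon M_X\to M_S$ which fixes $B$ pointwise and maps $A_X$ onto $A_S$.

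Consequently there are trace-preserving embeddings $(Gr_k^\pm\mc{P},Tr_k^f)\hookrightarrow M_{k,\pm}$, $k\geq0$, compatible with the inclusions, whose images generate the same $C^*$-algebras and von Neumann algebras as the embeddings of \cite{GJS10}. In particular, the tower generated by $f$ consists of $\mathrm{II}_1$ factors and has standard invariant $\mc{P}$.
\end{thm}

\begin{proof}
Take $\alpha$ from Proposition \ref{vN}. Since $\Lip(X(h))$ and $\Lip(S(h))$ are finite, Lemma \ref{continuous} applies to the fields $\alpha\circ X$ and $\alpha^{-1}\circ S$. Hence $\alpha(A_X)=A_S$.

As $\alpha$ fixes $B$, it induces trace-preserving isomorphisms $\G_k(A_X)\to\G_k(A_S)$ and $\G_k(M_X)\to\G_k(M_S)$ that respect shadings and inclusions. We compose these with the maps (\ref{evaluation}), which are injective and have dense range. The last assertion follows from Theorem 8 of \cite{GJS10}, which identifies the standard invariant of $\{M_{k,+}\}$ with $\mc{P}$.
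\end{proof}

The same proof in the scalar case gives the following.

\begin{cor}\label{scalar}
Let $X_1,\dots,X_n$ be bounded self-adjoint operators with conjugate variables $\D_jV(X)$, where $V$ is a self-adjoint polynomial. Suppose $\J\D V(X)\geq-\kappa$ in $M_n(W^*(X)\bar\otimes W^*(X)^{op})$, where $16\kappa\|\sum_jX_j^2\|<1$. Then $C^*(1,X_1,\dots,X_n)$ is isomorphic, preserving traces, to the unital $C^*$-algebra of $n$ free semicircular variables. In particular $W^*(X)\cong L(\mathbb{F}_n)$.
\end{cor}

\section{Convex and Non-convex Potentials}

\subsection{Convex potentials}

\begin{defi}
Let $v$ have radius $R>r$, and let $c\geq0$. We say $v$ is \emph{$c$-convex on the ball of radius $r$} if $X\mapsto\tau(v(X))-\frac c2\|X\|_2^2$ is convex on the fields with $\|X\|\leq r$, in every $M\supset B$. Equivalently, $(\D v)'(X)\geq c$ on $L^2$-fields for all such $X$.
\end{defi}

\begin{lem}\label{convex}
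Let $X$ be a field in $M$, and let $\xi$ be a power series map, possibly involving a second fixed field in $M$. Suppose that $J=\J\xi(X)$ is self-adjoint and that $\xi'(X)\geq c$ on fields in $M*_BM_S$. Then $J\geq c$.
\end{lem}

\begin{proof}
For a real polynomial $p$ let $\eta(h)=(p(J)\,dh)\#S$. Then $(\xi'(X)\eta)(h)=(p(J)J\,dh)\#S$. Hence $\omega(p(J)^2(J-c))\geq0$, where $\omega=\sum_i\ip{de_i,\,\cdot\,de_i}$. The positive functional $\omega$ is faithful on $M$-bimodular operators, because the $de_i$ generate $\K_M$. So $J\geq c$.
\end{proof}

\begin{cor}\label{allconvex}
The conclusions of Theorem \ref{main}, and of Corollary \ref{scalar} in the scalar case, hold for every free Gibbs field $X$ whose potential is $0$-convex on a ball containing $X$.
\end{cor}

\subsection{Solving the Schwinger--Dyson equation}

We construct solutions with a discrete form of the free Langevin dynamics of \cite{GS09}. Fix $v$ of radius $R>r$ and let $\xi=\D v$. For $\|X\|\leq r$, small $\epsilon>0$, and a semicircular field $S$ free from $X$, put
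\[
X^+=X-\tfrac{\epsilon^2}2\xi(X)+\epsilon S .
\]
If $X$ has a conjugate field $\zeta$, we call $\eta=\zeta-\xi(X)$ its \emph{defect}.

\begin{lem}\label{defect}
The field $X^+$ always has a conjugate field. If $X$ has defect $\eta$ and $\ip{\eta,\xi'(X)\eta}\geq c\|\eta\|_2^2$ with $c>0$, then for small $\epsilon$ the defect $\eta^+$ of $X^+$ satisfies
\[
\|\eta^+\|_2\leq(1-c\epsilon^2/4)\|\eta\|_2+C\epsilon^3 .
\]
Here $C$ and the threshold for $\epsilon$ depend only on $v$, $r$, and $c$.
\end{lem}

\begin{proof}
Let $F=P(X^+)$ for a polynomial $P$, and let $u$ be $\partial P$ evaluated at $X^+$. Then $\partial_SF=\epsilon u$ and $\partial_XF=(1-\frac{\epsilon^2}2\Hs)u$. As $\Hs$ is self-adjoint,
\[
\ip{dh,u}=\epsilon^{-1}\ip{dh,\partial_SF}=\ip{dh,\partial_XF}+\tfrac\epsilon2\ip{\Hs\,dh,\partial_SF}.
\]
Let $E$ be the expectation onto $M_{X^+}$. By (F1), $X^+$ has the conjugate field $\zeta^+=\epsilon^{-1}ES$. When $\zeta$ exists, also $\zeta^+=E\zeta_1$ with $\zeta_1=\zeta+\frac\epsilon2\xi'(X)S$. Since $E$ commutes with $\xi'(X^+)$,
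\begin{align*}
\zeta^+&=E\big[\zeta_1+\tfrac\epsilon2\xi'(X^+)(S-\epsilon\zeta_1)\big]\\
&=E\big[(1-\tfrac{\epsilon^2}2\xi'(X^+))\zeta+\tfrac\epsilon2(\xi'(X)+\xi'(X^+))S\big]+O(\epsilon^3).
\end{align*}
On the other hand, the trapezoid rule gives
\[
\xi(X^+)=(1-\tfrac{\epsilon^2}2\xi'(X^+))\xi(X)+\tfrac\epsilon2(\xi'(X)+\xi'(X^+))S+O(\epsilon^3).
\]
Subtracting, $\eta^+=E(1-\frac{\epsilon^2}2\xi'(X^+))\eta+O(\epsilon^3)$. The estimate follows, because $\xi'(X)$ is bounded and $\xi'(X^+)-\xi'(X)=O(\epsilon)$ on $L^2$-fields.
\end{proof}

\begin{rem}\label{limit}
Suppose that for every small $\epsilon$ we have fields $X^{(m)}$ of norm at most $r$, such that $X^{(m+1)}$ has the law of $(X^{(m)})^+$ and Lemma \ref{defect} applies for $m\geq1$ with a fixed $c$. Then the defect of $X^{(m)}$ is $O(\epsilon)$ for large $m=m(\epsilon)$. The ultraproduct of these fields as $\epsilon\to0$ is free Gibbs with potential $v$. Indeed, each component of the law converges in the finite-dimensional space $\mc{P}_n$, and the series $\xi$ converges uniformly on the ball, so (\ref{SD}) passes to the limit.
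\end{rem}

To keep the iteration inside a ball we use the rotation argument of Maurey and Pisier \cite{P86}.

\begin{lem}\label{confine}
Let $x$ be a field in $D\supset B$. Let $\Phi$ be a power series map in $X$ and $x$ whose Jacobian in $X$ satisfies $\|\J\Phi(X)\|\leq\lambda<1$ whenever $\|X-x\|\leq r$. Let $X^{(0)}=x$ and $X^{(m)}=\Phi(X^{(m-1)})+\epsilon S_m$, where the $S_m$ are free semicircular fields, free from $D$. If $\|X^{(j)}-x\|\leq r$ for $j<m$, then
\[
\|X^{(m)}-E_DX^{(m)}\|\leq\frac\pi2(1+\sqrt\delta)\frac{\epsilon}{\sqrt{1-\lambda^2}} .
\]
\end{lem}

\begin{proof}
Take further free copies $\tilde S_j$, and run the iteration with $S_j(\theta)=\cos\theta\,S_j+\sin\theta\,\tilde S_j$. The joint law of the iterates with $D$ does not depend on $\theta$. The derivatives $\dot S_j(\theta)$ are free semicircular fields, free from $D$ and the $S_j(\theta)$. With $J_i=\J\Phi(X^{(i)}(\theta))$, the chain rule gives
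\[
\dot X^{(m)}(h)=\epsilon\sum_{j=1}^m(J_j\cdots J_{m-1}\,dh)\#\dot S_j .
\]
By (\ref{khintchine}) this field has norm at most $(1+\sqrt\delta)\epsilon(1-\lambda^2)^{-1/2}$. Integrate over $[0,\pi/2]$ and apply the expectation onto $W^*(D,S_1,S_2,\dots)$, which sends $X^{(m)}(\pi/2)$ to $E_DX^{(m)}$.
\end{proof}

\begin{thm}\label{existence}
Let $v$ be a potential on $\mc{P}$ which is $c$-convex on the ball of radius $r$, where $c>0$ and $r>r_0:=\frac\pi2(1+\sqrt\delta)c^{-1/2}$. Then there is exactly one free Gibbs law with potential $v$ and $\|X\|<r$. It satisfies $\|X\|\leq r_0$ and the conclusions of Theorem \ref{main}.
\end{thm}

\begin{proof}
Take $D=B$, $x=0$, and $\Phi(X)=X-\frac{\epsilon^2}2\xi(X)$. By Lemma \ref{convex}, Lemma \ref{confine} applies with $\lambda=1-c\epsilon^2/2$ for small $\epsilon$. Every field has $E_BX=0$, because $H$ reverses the shading. By induction, $\|X^{(m)}\|\leq r_0+o(1)<r$ for all $m$. Remark \ref{limit} gives a solution with $\|X\|\leq r_0$, and Corollary \ref{allconvex} applies to it.

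For uniqueness, place two solutions $X,Y$ of norm less than $r$ in one algebra. Iterate from $X$ and from $Y$ with the same $S_m$, for $\lfloor t/\epsilon^2\rfloor$ steps. The iterates move by at most $Ct+\sqrt t\|S\|$, so they stay in the ball for some $t>0$ depending on $X,Y$ only through their norms. Their defects are $O(\epsilon)$ by Lemma \ref{defect}. For a field $Z$ with defect $\eta$, Taylor's formula, (\ref{adjoint}), and $\tau(\partial^*\partial P)=0$ give
\[
\tau(P(Z^+))-\tau(P(Z))=\tfrac{\epsilon^2}2\tau(\partial P\#\eta)+O(\epsilon^3).
\]
So each moment changes by $O(\epsilon)$ in total. Meanwhile each step multiplies the $\|\cdot\|_2$-distance by at most $\lambda$. An ultraproduct therefore gives a new pair of fields with the same two laws, at distance at most $e^{-ct/2}\|X-Y\|_2$. Repeating this makes the distance arbitrarily small, so the laws coincide.
\end{proof}

For example, let $\cup_\pm=1_\pm\cup$, and add to $v_0$ any finite non-negative combination of the rotation averages of the $\cup_\pm^m$. The result is $1$-convex on every ball, because $\tau(\cup_\pm^m(X))$ is a power of the $L^{2m}$-norm of a row. So Theorem \ref{existence} applies however large the coefficients are. In the perturbative regime it gives the following.

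\begin{cor}\label{small}
Let $\mc{P}$ have any depth, and let $v$ be a potential with $|v-v_0|_{4\sqrt\delta}\leq\delta/13$. Then there is a unique free Gibbs law with potential $v$ and $\|X\|<\frac72\sqrt\delta$, and it satisfies the conclusions of Theorem \ref{main}.
\end{cor}

\begin{proof}
Let $r=\frac72\sqrt\delta$. Since $\sup_nn(n-1)(7/8)^{n-2}<38$, the bound (\ref{derivative}) gives $\|(\D v)'(X)-1\|\leq38/208$ on $L^2$-fields for $\|X\|\leq r$. So $v$ is $0.81$-convex on this ball, and $r_0\leq\pi\sqrt\delta/0.9<r$.
\end{proof}

\begin{rem}
In finite depth, $|\cdot|_R$ is dominated by the norm $\|\cdot\|_{R,\sigma}$ of \cite{N14}, where $R\geq4\sqrt\delta$. Indeed, the latter dominates the weighted $\ell^1$-norm of the coefficients in an expansion into unit vectors of the Fock space. So Corollary \ref{small} contains the isomorphism of towers proved in \cite{N14}.
\end{rem}

\subsection{A potential with a different tower}

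Let $\Gamma=SL_3(\mathbb{Z})$, a finitely presented ICC group with property (T). Enumerate a large ball in $\Gamma$ as $g_1=e,g_2,\dots,g_n$, so that the valid relations of the form $g_i=g_lg_j$ present $\Gamma$. Let $\mc{P}$ be the tensor planar algebra, given by $B=\C^2$ and $H_+=\C^n$. It has finite depth and $\delta=n$. A field is now a tuple $X_1,\dots,X_n\in1_+M1_-$. Let $w$ be the rotation average of
\[
\sum_{g_i=g_lg_j}|X_iX_j^*-X_lX_1^*|^2+\sum_j|X_jX_j^*-1_+|^2 .
\]
In $D=M_2(L\Gamma)$ let $x_j=u_{g_j}\otimes e_{12}$. Then $x$ minimizes $\tau(w)$, so $\D w(x)=0$. The minimum is degenerate, since $\tau(w)$ is invariant under conjugation by unitaries in $B'\cap M$. For skew-adjoint $p\in L^2(B'\cap M)$ let $T_Xp$ be the $L^2$-field $[p,X]$. The adjoint map is $T_X^*\eta=-\sum_i[X(e_i),\eta(e_i)^*]$.

\begin{lem}\label{coercive}
There is $c>0$ such that $G:=(\D w)'(x)+T_xT_x^*\geq3c$ on the $L^2$-fields in every $M\supset D$.
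\end{lem}

\begin{proof}
The form of $(\D w)'(x)$ is twice the sum of the squared norms of the linearized relations. Suppose $\ip{\eta,G\eta}\to0$ along a sequence of unit vectors, and write $\eta_j=a_jx_j$. The second sum in $w$ forces $\|a_j+a_j^*\|_2\to0$, so we may take the $a_j$ skew-adjoint. Pass to the ultraproduct $\pi$ of the orthogonal representations $\operatorname{Ad}u$. We get vectors $a_j$, not all zero, with
\[
a_i-\pi(g_l)a_j=a_l-\pi(g_l)a_1\quad(g_i=g_lg_j),\qquad\sum_ja_j=0,\qquad\sum_j\pi(g_j)^{-1}a_j=0 .
\]
The first equations say that $g_j\mapsto a_j-\pi(g_j)a_1$ extends to a cocycle on $\Gamma$. By property (T) it is a coboundary \cite{BHV08}, so $a_j=p-\pi(g_j)p'$ for some vectors $p,p'$. The other two equations then give $\sum_j\|a_j\|^2=0$, a contradiction.
\end{proof}

\begin{thm}\label{counter}
For all large $\beta$ there is a free Gibbs field $X$ with the quartic potential $\beta w$ such that $1_+M_X1_+$, the von Neumann algebra generated by $Gr_0^+\mc{P}$, has a corner containing a $\mathrm{II}_1$ factor with property (T). In particular it is not isomorphic to $M_{0,+}$, or to any interpolated free group factor.
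\end{thm}

\begin{proof}
We add a drift along the conjugation orbits, as in Zwanziger's stochastic gauge fixing \cite{Z81}. Let $s=\beta\epsilon^2/2$ and
\[
\Phi(X)=U\big(X-s\D w(X)\big)U^*,\qquad U=\exp\big(-sT_x^*(X-x)\big).
\]
Then $\Phi(x)=x$ and $\Phi'(X)=1-sG+O(s\|X-x\|+s^2)$, with the corresponding expansion for $\J\Phi(X)$. The operator $G$ is the second derivative at $x$ of $\tau(w(X))+\frac12\|T_x^*(X-x)\|_2^2$. So the corresponding Jacobian is self-adjoint, and it is at least $3c$ by Lemmas \ref{coercive} and \ref{convex}. Hence there is $r>0$, independent of $\beta$, such that for $\|X-x\|\leq r$ and small $s$,
\begin{equation}\label{contract}
\|\J\Phi(X)\|\leq\lambda:=1-cs,\qquad\|\Phi(X)-x\|_2\leq\lambda\|X-x\|_2,\qquad(\D w)'(X)+T_XT_X^*\geq c .
\end{equation}
Let $X^{(m)}$ be as in Lemma \ref{confine}, and note that $\epsilon^2/(1-\lambda^2)\leq2/(c\beta)$.

We claim that $\|X^{(m)}-x\|\leq C\beta^{-1/2}\leq r$ for large $\beta$, with $C$ independent of $\beta$, $\epsilon$, and $m$. Assume this for all earlier indices. By freeness,
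\[
\|X^{(j)}-x\|_2^2\leq\lambda^2\|X^{(j-1)}-x\|_2^2+2n\epsilon^2\qquad(j\leq m),
\]
so $\|X^{(m)}-x\|_2^2\leq4n/(c\beta)$. Give the $j$th components of $x,S_1,S_2,\dots$ the degree $g_j\in\Gamma$, and their adjoints the degree $g_j^{-1}$. Since $w$ and $U$ have degree $e$, the element $X_j^{(m)}$ is a norm limit of combinations of words of degree $g_j$. The expectation $E_D$ preserves degree by the Wick formula, because $E_B$ kills the words in $x$ of non-trivial degree. So $E_DX_j^{(m)}\in\C x_j$, and consequently
\[
\|E_DX^{(m)}-x\|\leq\|E_DX^{(m)}-x\|_2\leq\|X^{(m)}-x\|_2 .
\]
Together with Lemma \ref{confine}, this proves the claim.

The unitary $U$ commutes with $B$, so $U^*S_{m+1}U$ is again semicircular and free from $D,S_1,\dots,S_m$. Thus $X^{(m+1)}$ has the law of $(X^{(m)})^+$ for the potential $\beta w$. Next, the defect $\eta=\zeta-\beta\D w(X)$ of any field $X$ satisfies $T_X^*\eta=0$. Indeed, $T_X^*\D w(X)=0$ by conjugation invariance. For a polynomial $P$ commuting with $B$, and $\sigma$ as in Lemma \ref{forms},
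\[
\sum_i\ip{\zeta(e_i),[P,X(e_i)]}=\sum_i\ip{de_i,[\partial P,X(e_i)]+[P,de_i]}=-\tau(\sigma\partial P)+n\tau(P)-n\tau(P)=0,
\]
so $T_X^*\zeta=0$ as well. By the last inequality in (\ref{contract}), Lemma \ref{defect} applies along the iteration with the constant $c\beta$. Remark \ref{limit} now gives a free Gibbs field $X$, in some $\tilde M\supset D$, with $\|X-x\|\leq C\beta^{-1/2}$.

Let $N=1_+M_X1_+$. It contains $X_jX_1^*$, which is within $O(\beta^{-1/2})$ of $u_{g_j}$. So the Jones projection $e_N$ is an almost invariant unit vector for the conjugation action of $\Gamma$ on $L^2(\ip{1_+\tilde M1_+,e_N})$. For large $\beta$, property (T) gives a non-zero $L\Gamma$-central vector. By Popa's intertwining theorem \cite[Theorem 2.1]{P06}, a corner of $L\Gamma$ then embeds in a corner of $N$. This corner of $L\Gamma$ is a $\mathrm{II}_1$ factor with property (T), and such a factor does not embed in an interpolated free group factor \cite{CJ85}. Finally, $M_{0,+}$ is an interpolated free group factor because $\mc{P}$ has finite depth \cite{GJS11}.
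\end{proof}

\end{document}
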